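\documentclass[11pt]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\Ht}{H_{\mathrm{top}}}
\newcommand{\ux}{\underline{x}}
\newcommand{\oo}{\mathbf o}

\title[Sharp restriction estimates for paraboloids]{Sharp finite field restriction estimates for the paraboloid in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $L^p\to L^r$ norm of the Fourier extension operator for the paraboloid in $F^d$, up to a constant depending only on $d$. The result covers all exponents, all $d\ge2$ and all finite fields $F$ of odd characteristic. In particular, the operator is bounded at the diagonal endpoint $p=r=\frac{2d}{d-1}$, and the optimal $L^2$ estimate holds in every dimension. The main ingredient is a weighted $L^2$ inequality governed by the degree of an auxiliary polynomial, which we deduce from the hard Lefschetz theorem.
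\end{abstract}

\maketitle

\section{Introduction}
Mockenhaupt and Tao \cite{MT04} posed the restriction problem over finite fields as a model for the Euclidean one, and the paraboloid has been its main test case. Let $F$ be a finite field of odd order $q$, let $d\ge2$, and write $n=d-1$. Give $F^d$ the counting measure, and give the paraboloid $P=\{(\xi,\xi\cdot\xi):\xi\in F^{n}\}$ the uniform probability measure $d\sigma$. For a fixed nontrivial additive character $e$ of $F$, the extension operator is
$$\E f(x)=(fd\sigma)^\vee(x)=q^{-n}\sum_{\eta\in P}f(\eta)e(x\cdot\eta).$$
Its norm from $L^p(P,d\sigma)$ to $L^r(F^d)$ is denoted by $R^*(p\to r)$. The problem is to decide when $R^*(p\to r)\lesssim1$. Constants implied by $\lesssim$ and $\sim$ will depend only on $d$.

The answer involves the largest dimension $k$ of an affine subspace of $P$. If $d$ is even then $k=\frac{d-2}2$. If $d\equiv3\pmod4$ and $-1$ is not a square, which we call the \emph{elliptic case}, then $k=\frac{d-3}2$. Otherwise $k=\frac{d-1}2$. The conditions
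\begin{equation}\label{eq:MT}
r\ge\frac{2d}{d-1}\qquad\text{and}\qquad \frac{d-k}r\le\frac{d-1-k}{p'}
\end{equation}
are necessary \cite{MT04}, and they have been conjectured to be sufficient; see \cite{IKL,Ko16,KPV}.

Most earlier work concerns $p=2$, where the expected range is $r\ge\frac{2(d-k)}{d-k-1}$. This range was obtained in \cite{MT04} for $d=2$, and also for $k=\frac{d-1}2$, where it is the Stein--Tomas range. In even dimensions, after progress in \cite{IK09,LL10,Ko16}, Iosevich, Koh and Lewko \cite{IKL} proved the optimal estimate $R^*(2\to\frac{2d+4}d)\lesssim1$ for $d\ge8$. They also obtained $r>\frac83$ for $d=6$ and $r\ge\frac{28}9$ for $d=4$. Lewko \cite{Le26a} supplied the endpoint for $d=6$, and Rudnev and Shkredov \cite{RS18} reached $r=3$ for $d=4$ over prime fields.

In the elliptic case the expected range is $r\ge\frac{2d+6}{d+1}$, and Koh, Pham and Vinh \cite{KPV} proved $r\ge\frac{2d+4}d$ for $d\ge7$. For $d=3$ the known ranges are $r>\frac{32}9$ in general \cite{Le24,Le26a} and $r>\frac{10}3$ over prime fields \cite{Le26b,MX26}. When $d$ is odd and $-1$ is a square, Lewko \cite{Le14} used Kakeya estimates to go slightly below the Stein--Tomas exponent for some $p>2$. For spheres in even dimensions, the sharp $L^2$ estimate is a recent theorem of Pham and Xue \cite{PX26}.

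We settle the problem for the paraboloid, including all endpoints.

\begin{theorem}\label{thm:main}
For every $d\ge2$ and every finite field $F$ of odd order $q$,
\begin{equation}\label{eq:ends}
R^*\Big(\frac{2d}{d-1}\to\frac{2d}{d-1}\Big)\lesssim1\qquad\text{and}\qquad R^*\Big(2\to\frac{2(d-k)}{d-k-1}\Big)\lesssim1.
\end{equation}
More generally, for all $1\le p,r\le\infty$,
\begin{equation}\label{eq:order}
R^*(p\to r)\sim 1+q^{\frac dr-\frac n2}+q^{\frac{d-k}r+\frac kp-\frac n2}+q^{\frac{d-k}r-\frac{n-k}{p'}}+q^{\frac dr-\frac n{p'}}.
\end{equation}
Hence $R^*(p\to r)\lesssim1$ if and only if \eqref{eq:MT} holds and
\begin{equation}\label{eq:third}
\frac{d-k}r+\frac kp\le\frac{d-1}2.
\end{equation}
\end{theorem}

For even $d$, the admissible points $(\frac1p,\frac1r)$ therefore form the closed convex hull of
$$(0,0),\quad(1,0),\quad\Big(\frac12,\frac d{2d+4}\Big),\quad\Big(\frac{d-1}{2d},\frac{d-1}{2d}\Big),\quad\Big(0,\frac{d-1}{2d}\Big).$$
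The theorem of \cite{IKL} concerns the third vertex. When $k=0$ or $k=\frac{d-1}2$, condition \eqref{eq:third} is part of \eqref{eq:MT}, so the conjecture is true as stated. In the other cases \eqref{eq:third} is an additional restriction, which comes from an elementary example, and the conjecture has to be amended to include it.

The proof combines the polynomial method of Dvir \cite{Dv09}, used with multiplicities and random translations as in Ellenberg, Oberlin and Tao \cite{EOT}, with a weighted inequality, Lemma \ref{lem:key}. That lemma takes over the role of the fact that a polynomial of degree $D$ which does not vanish on a line has at most $D$ zeros on it. We obtain it from a positivity statement in $\ell$-adic cohomology of the kind predicted by Grothendieck's standard conjecture of Hodge type \cite{Gr69}. No conjecture is assumed: we prove the statement we need from the weight and Lefschetz theorems of \cite{De80,BBD}. The general idea of extracting positivity from hard Lefschetz appears in the work of Bloch and Gieseker \cite{BG71} and of de Cataldo and Migliorini \cite{CM02}.

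\subsection{The weighted formulation}
We write $x=(\ux,t)$ for points of $F^d$ and put $Q(\xi)=\xi\cdot\xi$. When convenient we identify $P$ with $F^n$. Norms and inner products of functions on $P$ refer to $d\sigma$.

For $x\in F^d$ let $\Pi_x$ be the rank one orthogonal projection on $L^2(P,d\sigma)$ given by $\langle\Pi_xf,h\rangle=\E f(x)\overline{\E h(x)}$. For a weight $w:F^d\to[0,\infty)$ put
$$M_w=\sum_xw(x)\Pi_x,\qquad\text{so that}\qquad\langle M_wf,f\rangle=\sum_xw(x)|\E f(x)|^2.$$
By Plancherel's theorem the map $f\mapsto\E f(\cdot,t)$ is unitary for each $t$. Consequently
\begin{equation}\label{eq:planch}
\|\E f\|_2^2=q\|f\|_2^2\qquad\text{and}\qquad\|M_w\|\le q\|w\|_\infty .
\end{equation}
By duality, for $1<s<\infty$,
\begin{equation}\label{eq:dual}
\|\E f\|_{\frac{2s}{s-1}}^2=\sup\big\{\langle M_wf,f\rangle:\ w\ge0,\ \|w\|_s\le1\big\}.
\end{equation}
The theorem is trivial for bounded $q$, so we assume from now on that $q>8n$.

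\section{Weighted estimates from vanishing polynomials}
Let $w:F^d\to\mathbb Z_{\ge0}$ and let $D\ge1$ be an integer. Let $I(w,D)$ be the space of polynomials in $d$ variables over $\overline F$, of degree at most $D$, which vanish to order at least $w(x)$ at every $x\in F^d$. Let $Z(w,D)\subseteq\overline F^{\,d}$ be their common zero set. Writing $R_D$ for the homogeneous part of degree $D$ of a polynomial $R$, put
$$B(w,D)=\{v\in F^n:\ R_D(v,1)=0\text{ for all }R\in I(w,D)\}.$$
The following lemma is proved in Sections \ref{sec:model} and \ref{sec:pos}.

\begin{lemma}\label{lem:key}
Let $w$ and $D$ be as above.
\begin{enumerate}
\item[(a)] If $|B(w,D)|<q^n/(2n+1)$, then there is a set $B\subset P$ with $|B|=|B(w,D)|$ such that $\langle M_wf,f\rangle\le2D\|f\|_2^2$ whenever $f$ vanishes on $B$.
\item[(b)] If $\dim Z(w,D)\le d/2$, then $\|M_w\|\le2(D+1)$.
\item[(c)] In the elliptic case, the conclusion of \textup{(b)} also holds if $\dim Z(w,D)=\frac{d+1}2$ and every irreducible component of that dimension has degree at most $q/4$.
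\end{enumerate}
\end{lemma}

We draw two consequences. Both use the usual count of coefficients: a nonzero polynomial of degree at most $D$ in $j$ variables, vanishing to orders at least $a_1,a_2,\dots$ at given points, exists as soon as
\begin{equation}\label{eq:count}
\sum_ia_i^j\le(D/j)^j.
\end{equation}
Indeed, $\binom{a+j-1}j\le a^j$ and $\binom{D+j}j>(D/j)^j$.

\begin{lemma}\label{lem:L2}
Every weight $w$ satisfies $\|M_w\|\lesssim\|w\|_{d-k}$.
\end{lemma}
\begin{proof}
Put $j=d-k$, $m=16j$ and $D=4jq$, and normalize so that $\|w\|_j=q$. By \eqref{eq:planch}, the points where $w<m$ contribute $O(q)$. After discarding them and rounding up, we may assume that $w$ is integer valued, that $w\ge m$ on its support, and that $\|w\|_j\le2q$. Write $Z=Z(w,D)$.

Let $\pi:\overline F^{\,d}\to\overline F^{\,j}$ be a linear surjection. By \eqref{eq:count} there is a nonzero polynomial $R$ of degree at most $D$ which vanishes to order at least $2w(x)$ at each $\pi(x)$. Its Hasse derivatives of order less than $m$, composed with $\pi$, lie in $I(w,D)$. Thus $R$ vanishes to order at least $m$ on $\pi(Z)$.

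A variety of dimension at least $j$ has dense image under a generic $\pi$, so $\dim Z\le j-1$. A generic $\pi$ maps a component of dimension $j-1$ onto a hypersurface of the same degree. The $m$-th power of the equation of this hypersurface divides $R$, so the degree is at most $D/m=q/4$. Now $j-1=\frac{d+1}2$ in the elliptic case, and $j-1\le d/2$ otherwise. Parts (b) and (c) of Lemma \ref{lem:key} give $\|M_w\|\le2(D+1)\lesssim q$.
\end{proof}

\begin{lemma}\label{lem:exc}
Put $\kappa=8d$. Suppose that $\lambda,\mu>0$, that $w\ge\mu/q$ on its support, and that $\kappa\|w\|_d\le\lambda\le\mu/\kappa$. Then there is a set $B\subset P$ with
$$\sigma(B)\lesssim\frac\lambda\mu\Big(\frac{\|w\|_d}\lambda\Big)^d$$
such that $\langle M_wf,f\rangle\lesssim\lambda\|f\|_2^2$ whenever $f$ vanishes on $B$.
\end{lemma}
\begin{proof}
We may assume that $w\ne0$ and, by scaling, that $\mu=q$. Then $w'=\lceil w\rceil\le2w$ and $D=\lceil\lambda\rceil\le2\lambda$. The integer
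$$m=\Big\lfloor\Big(\frac D{d\|w'\|_d}\Big)^d\Big\rfloor$$
satisfies $m\ge1$ and $m\gtrsim(\lambda/\|w\|_d)^d$. Let $\beta=q^{-n}|B(w',D)|$. Averaging over translations gives $a_1,\dots,a_m\in F^n$ such that the union $B'$ of the sets $B(w',D)+a_i$ has density at least $1-(1-\beta)^m\ge\frac12\min(1,m\beta)$.

By \eqref{eq:count} there is a nonzero $R$ with $R(\ux+ta_i,t)\in I(w',D)$ for every $i$. After multiplication by a power of $t$, it has degree exactly $D$. Then $R_D(\cdot,1)$ is a nonzero polynomial vanishing on $B'$, and the Schwartz--Zippel lemma gives
$$\min(1,m\beta)\le\frac{2D}q\le\frac{4\lambda}q\le\frac1{2d}.$$
Hence $\beta\le4\lambda/(qm)<1/(2n+1)$, and Lemma \ref{lem:key}(a) applies to $w'$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
The second estimate in \eqref{eq:ends} follows from Lemma \ref{lem:L2} and \eqref{eq:dual}. For the first, let $r=\frac{2d}{d-1}$, $\|f\|_r=1$ and $\|w\|_d=1/\kappa$. We must show that $\|w^{1/2}\E f\|_2\lesssim1$. The factor $\lambda/\mu$ in Lemma \ref{lem:exc} will let us sum over dyadic levels without a logarithmic loss.

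By \eqref{eq:planch} we may discard the points where $w<\kappa/q$. For $i\ge0$ let $w_i$ be the restriction of $w$ to the set where $\kappa2^i\le qw<\kappa2^{i+1}$, and let $w_{\ge i}=\sum_{l\ge i}w_l$. Apply Lemma \ref{lem:exc} to $w_{\ge i}$ with $\lambda=1$ and $\mu=\kappa2^i$. This produces sets $B_i$ with $\sigma(B_i)\lesssim2^{-i}$, which are empty for large $i$. Let $g_i$ be the restriction of $f$ to $(B_0\cap\dots\cap B_{i-1})\setminus B_i$, where the empty intersection is $P$. Put $h_i=\sum_{l>i}g_l$. Then $f=\sum_i g_i$ and $h_i$ is supported on $B_i$, so H\"older's inequality gives
$$\|g_i\|_2+\|h_i\|_2\lesssim2^{-i/(2d)}.$$
We decompose
$$w^{1/2}\E f=\sum_{i\ge0}w_{\ge i}^{1/2}\E g_i+\sum_{i\ge0}w_i^{1/2}\E h_i=I+II.$$
Since $g_i$ vanishes on $B_i$, we have $\|I\|_2\lesssim\sum_i\|g_i\|_2\lesssim1$.

To bound $II$, apply Lemma \ref{lem:exc} to $w_i$ with $\mu=\kappa2^i$ and $\lambda=2^j$, for $0\le j\le i$. The resulting sets $B_{i,j}$ satisfy
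\begin{equation}\label{eq:Bij}
\sigma(B_{i,j})\lesssim2^{j-i}\,2^{-jd}\|w_i\|_d^d.
\end{equation}
Partition the points $\eta\in P$ according to the least $j$ with $\eta\notin B_{i,j}$, taking $j=i+1$ if there is none. Use Lemma \ref{lem:exc} on the pieces with $j\le i$, and \eqref{eq:planch} on the last piece. This gives
$$\|w_i^{1/2}\E h_i\|_2\lesssim\|h_i\|_2+\sum_{j=0}^i2^{j/2}\|f1_{B_{i,j}}\|_2 .$$
Put $u_l=\sum_{j\ge0}2^j1_{B_{j+l,j}}$. At each point this sum is at most twice its largest term, so \eqref{eq:Bij} yields $\|u_l\|_d^d\lesssim2^{-l}\sum_j\|w_{j+l}\|_d^d\lesssim2^{-l}$. The terms of $II$ have disjoint supports. Minkowski's inequality in $l=i-j$ and H\"older's inequality therefore show that
$$\|II\|_2\lesssim1+\sum_{l\ge0}\Big(\int|f|^2u_l\,d\sigma\Big)^{1/2}\le1+\sum_{l\ge0}\|u_l\|_d^{1/2}\lesssim1.$$
This proves \eqref{eq:ends}.

We turn to the upper bound in \eqref{eq:order}. In the $(\frac1p,\frac1r)$ square let
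$$\mathsf a=\Big(\frac n{2d},\frac n{2d}\Big),\qquad\mathsf b=\Big(\frac12,\frac{n-k}{2(d-k)}\Big),\qquad\mathsf c=\Big(\frac12,\frac12\Big).$$
Combine \eqref{eq:ends}, \eqref{eq:planch}, the bound $\|\E f\|_\infty\le\|f\|_1$ and H\"older's inequality. They show that the norm is $O(1)$ at $\mathsf a$, $\mathsf b$, $(0,0)$, $(1,0)$ and $(0,\frac n{2d})$. It is $q^{1/2}$ at $\mathsf c$, at most $q^{(d+1)/2}$ at $(0,1)$ and $(\frac12,1)$, and at most $q^d$ at $(1,1)$. These bounds agree with the five terms of \eqref{eq:order}, in order, on the five sets
\begin{gather*}
\{(0,0),(1,0),\mathsf b,\mathsf a,(0,\tfrac n{2d})\},\qquad\{(0,\tfrac n{2d}),\mathsf a,\mathsf c,(\tfrac12,1),(0,1)\},\\
\{\mathsf a,\mathsf b,\mathsf c\},\qquad\{\mathsf b,(1,0),\mathsf c\},\qquad\{(1,0),(1,1),(\tfrac12,1),\mathsf c\}.
\end{gather*}
The convex hulls of these sets cover the square, so the Riesz--Thorin theorem gives the upper bound.

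For the lower bound, let $W\subset F^n$ be a subspace of dimension $j\in\{0,k\}$ on which $Q$ vanishes. The form $Q$ induces a nondegenerate form on $W^\perp/W$. Evaluating a Gauss sum, we find that
$$|\E1_{W^\perp}|=q^{-n/2}\quad\text{and}\quad|\E1_W|=q^{j-n}\qquad\text{on }W^\perp\times(F\setminus\{0\}).$$
This set has $\sim q^{d-j}$ points, while $\|1_{W^\perp}\|_p=q^{-j/p}$ and $\|1_W\|_p=q^{(j-n)/p}$. These four examples give the last four terms of \eqref{eq:order}, and $\E1(0)=1$ gives the first. Finally, the second condition in \eqref{eq:MT} implies $\frac dr\le\frac n{p'}$, so the last assertion of the theorem follows. \qed

\section{A cohomological model for the extension operator}\label{sec:model}
We now realize $L^2(P,d\sigma)$ as a cohomology group on which each $\Pi_x$ is given by a divisor. This reduces Lemma \ref{lem:key} to a positivity property of effective divisors.

\subsection{Background}
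Schemes are quasi-projective over $\overline F$, and ``generic'' means belonging to a suitable dense Zariski open set. Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Tate twists are omitted.

For a regular function $h$, let $\LL(h)$ be the Artin--Schreier sheaf \cite{De77}. It is the summand of the direct image of the constant sheaf under the cover $u^q-u=h$ on which pullback by $u\mapsto u+a$ acts as $e(a)$. We have $\LL(h+h')=\LL(h)\otimes\LL(h')$, and $\LL(h^q-h)$ is trivial. The compactly supported cohomology of $\LL(Q/4)$ on $\mathbb A^n$ is a line $\mathsf G$ in degree $n$. This line maps isomorphically to ordinary cohomology, and Frobenius acts on it by $(-1)^n$ times a Gauss sum of modulus $q^{n/2}$.

When coefficients are not displayed, they are a rank one local system of finite order that is clear from the context. Line bundles are written additively, and $Lf$ denotes the cup product of $c_1(L)$ with $f$. If $Y\subset Z$ is the zero locus of a section of $L$, then $f\mapsto Lf$ is restriction to $Y$ followed by the Gysin map $H^j_c(Y)\to H^{j+2}_c(Z)$. We use three standard theorems.

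\smallskip\noindent\textbf{(W) Weights} \cite[3.3.1]{De80}. The Frobenius weights of $H^j_c(Z)$ are at most $j$. Write $\Ht^j(Z)$ for the summand of weight exactly $j$. It follows that for closed $Z'\subset Z$ the sequence
$$0\to\Ht^j(Z\setminus Z')\to\Ht^j(Z)\to\Ht^j(Z')$$
is exact. By Mayer--Vietoris, a class in $\Ht^j(Z)$ is zero if it vanishes on every member of a finite closed cover. Gysin maps and products with divisors send $\Ht^j$ to $\Ht^{j+2}$.

\smallskip\noindent\textbf{(WL) Weak Lefschetz.} Suppose that a finite dimensional linear system defines a quasi-finite morphism from $Z$ to projective space. Let $\mathcal G$ be a constructible complex on $Z$ with no cohomology sheaves in degrees above $b$. For a generic member $Y$ of the system, the Gysin map $H^j_c(Y,\mathcal G)\to H^{j+2}_c(Z,\mathcal G)$ is bijective for $j\ge b+\dim Z$ and surjective for $j=b+\dim Z-1$.

This is the dual form of Deligne's weak Lefschetz theorem; see the appendix to \cite{Ka93}. To deduce it, push $\mathcal G$ forward to projective space with compact supports. For a generic hyperplane $i$, generic base change \cite{De77} gives $i^!=i^*[-2]$ on this complex. Then apply Artin's vanishing theorem \cite[4.1.1]{BBD} on the affine complement.

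\smallskip\noindent\textbf{(HL) Hard Lefschetz.} Let $Z$ have pure dimension $m+1$, and let $\Lambda$ be an ample line bundle on $Z$. If $f\in H^m_c(Z)$ and $\Lambda f=0$, then $f$ maps to zero in the ordinary cohomology of the smooth locus of $Z$.

Indeed, let $\overline Z$ be the closure of $Z$ in a projective embedding given by a multiple of $\Lambda$. The map in question factors through the intersection cohomology of $\overline Z$ with coefficients in the local system, compatibly with cup product. The hyperplane class maps $IH^m(\overline Z)$ isomorphically to $IH^{m+2}(\overline Z)$ by \cite[5.3.2 and 5.4.10]{BBD}.

\subsection{The model}
Let $C$ be the smooth projective curve with affine part $C_0=\{z^2=t^q-t\}$. It is a double cover of the $t$-line, branched over $\mathbb P^1(F)$. Let
$$X_0=\{(\ux,t,y,z):\ \ux,y\in\mathbb A^n,\ \ \ux^q-\ux=zy,\ \ t^q-t=z^2\},$$
where $\ux^q$ is taken coordinatewise. The formulas
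$$\ux'=\frac{\ux}t,\qquad t'=-\frac1t,\qquad y'=\frac{ty-z\ux}{t^{(q+1)/2}},\qquad z'=\frac z{t^{(q+1)/2}}$$
define an automorphism of $X_0\cap\{t\ne0\}$. Using $\ux^q=\ux+zy$, one checks that
$$Q(y)-Q(y')=h^q-h,\qquad h=Q(\ux)/t.$$
We may therefore glue two copies of $(X_0,\LL(Q(y)/4))$ along this automorphism. The result is a variety $X$ with a rank one local system $\LL$, both defined over $F$, and a smooth affine morphism $\pi:X\to C$. The variety $X$ is irreducible of dimension $d$. From now on the coefficients on $X$, on its powers and on their subschemes are those induced by $\LL$.

Let $A$ be the fiber of $\pi$ over $t=\infty$. It is ample on $X$ because $\pi$ is affine, and every fiber has the same cohomology class. Each fiber over $\mathbb P^1(F)$ is a disjoint union of $q^n$ copies of $\mathbb A^n$. These copies are the divisors
$$E_x=\{(\ux,t)=x\}\quad(x\in F^d),\qquad E'_v=\{(\ux',t')=(v,0)\}\quad(v\in F^n),$$
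taken with their reduced structure. Each has compactly supported cohomology $\mathsf G$.

\begin{lemma}\label{lem:model}
The group $H^j_c(X)$ vanishes unless $n\le j\le n+2$. The group $H^n_c(X)=\Ht^n(X)$ injects into $H^n(X)$, and $A:H^n_c(X)\to H^{n+2}_c(X)$ is bijective.

For a divisor $L$ define $\Phi(L)\in\operatorname{End}H^n_c(X)$ by $Lf=A\,\Phi(L)f$. Then $H^n_c(X)$ can be identified with $L^2(P,d\sigma)$ so that $\Phi(E_x)=\Pi_x$, and so that the operators $\Phi(E'_v)$ are, in some order, the multiplications by the indicators of the points of $P$.
\end{lemma}
\begin{proof}
The map $X_0\to\mathbb A^n\times\mathbb A^1$ given by $(y,z)$ is a torsor under the group $F^d$, which translates $(\ux,t)$. The direct image of $\LL$ is the sum over $(\xi,\xi_d)\in F^d$ of the sheaves
$$\LL\big(Q(y)/4+z\,\xi\cdot y+\xi_dz^2\big)=\LL\big(Q(y+2z\xi)/4+(\xi_d-Q(\xi))z^2\big).$$
An element $x\in F^d$ acts on this summand by $e(x\cdot(\xi,\xi_d))$. Pushing the summand forward to the $z$-line with compact supports gives $\mathsf G\otimes\LL((\xi_d-Q(\xi))z^2)$, in degree $n$. This sheaf has a nonzero section exactly when $(\xi,\xi_d)\in P$.

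Since $z:C_0\to\mathbb A^1$ is finite \'etale, $R\pi_!\LL$ is on $C_0$ a local system of rank $q^n$ in degree $n$. Its space of sections has dimension $q^n$, with one eigenline for each $\eta\in P$, so it is constant. The same holds on the other chart, and hence on $C$. Thus $H^j_c(X)=H^{j-n}(C)\otimes H^n_c(X)$, and $H^n_c(X)$ restricts isomorphically to $H^n_c$ of each fiber. Together with the properties of $\mathsf G$, this proves the first paragraph of the lemma.

Fix a generator of $\mathsf G$. Translations permute the components of the fiber over $t=0$ transitively, so each eigenline restricts nontrivially to $E_0$. Let $b_\eta$ be its element that restricts to the generator, and identify a function $f$ on $P$ with $q^{-n}\sum_\eta f(\eta)b_\eta$. The restriction of $f$ to $E_x$ is then $\E f(x)$.

As $E$ runs over the components of one fiber, the operators $\Phi(E)$ sum to the identity, and $\Phi(E)$ factors through restriction to $E$. So they are the coordinate projections for the isomorphism $H^n_c(X)\cong\bigoplus_EH^n_c(E)$. For finite $t$ this isomorphism is the unitary map $f\mapsto\E f(\cdot,t)$, whence $\Phi(E_x)=\Pi_x$.

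Finally, translation of $\ux$ by $a\in F^n$ extends to $(X,\LL)$. In the second chart it sends $(\ux',y')$ to $(\ux'-t'a,\,y'-z'a)$, so it preserves each $E'_v$. The rank one projections $\Phi(E'_v)$ therefore commute with these translations, which act on the $b_\eta$ by distinct characters. This proves the last claim.
\end{proof}

\subsection{Reduction to positivity}
Let $K$ be the cyclotomic field generated by the values of $e$, and let $\Gamma=\operatorname{Gal}(K/\mathbb Q)$. In the basis of point indicators, the matrices $\Pi_x$ have entries in $K$. If $\tau\in\Gamma$ raises roots of unity to the power $a$, then $\tau\Pi_x=\Pi_{ax}$. The next lemma is proved in Section \ref{sec:pos}.

\begin{lemma}\label{lem:pos}
Let $V\subset P$ satisfy $|P\setminus V|<q^n/(2n+1)$, and let $M=2D-M_w$, with $D$ and $w$ integral. Suppose that for each $\tau\in\Gamma$ there is an effective divisor $Y_\tau$ on $X$ such that $\Phi(Y_\tau)=\tau M$ and
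$$(Af)|_{Y_\tau}=0\ \text{ in }H^{n+2}_c(Y_\tau)\quad\text{for all $f$ supported on $V$.}$$
Then $\langle Mf,f\rangle\ge0$ for all $f$ supported on $V$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Let $R\in I(w,D)$ be nonzero. As a function on $X$, it vanishes to order at least $w(x)$ along $E_x$. The function $(t')^DR$ is regular on the second chart, and $t'$ vanishes to order two along $A$. Therefore
$$Y_R=\operatorname{div}(R)+2DA-\sum_xw(x)E_x$$
is effective, and $\Phi(Y_R)=2D-M_w$. A Galois conjugate of $M_w$ is obtained by dilating $w$. Dilation preserves the hypotheses of Lemma \ref{lem:key} and leaves the set $B(w,D)$ unchanged. So the constructions below provide the divisors required by Lemma \ref{lem:pos} for all $\tau$ at once.

\smallskip
(a) Choose $R\in I(w,D)$ with $R_D(v,1)\ne0$ for all $v\notin B(w,D)$. For such $v$, the function $(t')^DR$ equals $\pm R_D(v,1)$ on $E'_v$, so $E'_v$ is disjoint from $Y_R$. Let $V\subset P$ correspond to these $v$ under Lemma \ref{lem:model}. If $f$ is supported on $V$, then $Af=\sum_{v\notin B(w,D)}E'_vf$, which restricts to zero on $Y_R$. Lemma \ref{lem:pos} gives the result with $B=P\setminus V$.

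\smallskip
(b) Let $X_F\subset X$ be the union of the fibers over $\mathbb P^1(F)$. Its compactly supported cohomology lies in degree $n$. Its complement is an \'etale double cover of $U=\{(\ux,t)\in\mathbb A^d:t\notin F\}$. For closed $Z\subset\mathbb A^d$, let $Z^*$ be the preimage of $Z\cap U$ in this cover, and put $\widehat Z=X_F\cup Z^*$. Then $\widehat Z$ is closed in $X$, and $H^j_c(\widehat Z)=H^j_c(Z^*)$ for $j\ge n+2$. Restriction gives a map
$$\theta_Z:H^{n+2}_c(X)\to H^{n+2}_c(\widehat Z)=H^{n+2}_c(Z^*).$$

Take $Z=Z(w,D)$. In both (b) and (c) we have $2\dim Z\le n+2$, so $H^{n+3}_c(\widehat Z)=0$. Since $H^{n+4}_c(X)=0$, it follows that $H^{n+4}_c(X\setminus\widehat Z)=0$. The space $I(w,D+1)$ contains all products of elements of $I(w,D)$ with affine functions, so it defines a quasi-finite morphism on $X\setminus\widehat Z$. Let $Y=Y_R$ for a generic $R\in I(w,D+1)$, formed with $D+1$ in place of $D$. By (WL), $H^{n+2}_c(Y\setminus\widehat Z)=0$. Hence $H^{n+2}_c(Y\cup\widehat Z)$ injects into $H^{n+2}_c(\widehat Z)$.

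Thus, if $\theta_Z=0$, every class $Af$ vanishes on $Y$, and Lemma \ref{lem:pos} with $V=P$ gives $\|M_w\|\le2(D+1)$. In case (b) we have $2\dim Z\le n+1$, so the target of $\theta_Z$ is zero.

\smallskip
(c) It remains to show that $\theta_Z=0$ here as well. Its target is now a top degree cohomology group, which is the direct sum of the groups for the components of dimension $\frac n2+1$. So it suffices to prove that $\theta_{Z_1}=0$ for every irreducible $Z_1$ of this dimension and of degree $\delta\le q/4$.

Suppose first that $Z_1$ is defined over $F$. The involution $(y,z)\mapsto(-y,-z)$ acts on $(X,\LL)$. On $\mathsf G$ it acts by $(-1)^n=1$. Indeed, by the K\"unneth formula it is enough to see that it acts by $-1$ in one variable, where the invariants are $H^1_c(\mathbb A^1,\LL(y/4))=0$. The involution therefore acts trivially on $H^{n+2}_c(X)$, and $\theta_{Z_1}$ takes values in the invariant subspace
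$$H^{n+2}_c\Big(Z_1\cap U,\ \LL\Big(\frac{Q(\ux^q-\ux)}{4(t^q-t)}\Big)\Big).$$
This space is zero unless the sheaf is geometrically trivial on the smooth locus. In that event Frobenius acts on it by $\zeta q^{n/2+1}$, where $\zeta$ is a value of $e$ and so has odd order. In the elliptic case, however, the Gauss sum attached to $\mathsf G$ is $(-q)^{n/2}=-q^{n/2}$. So Frobenius acts on $H^{n+2}_c(X)$ by $-q^{n/2+1}$. Since $\theta_{Z_1}$ commutes with Frobenius, it is zero.

Suppose next that $Z_1$ is not defined over $F$. Compose $f\mapsto\theta_{Z_1}(Af)$ with any linear functional, and write the result as $f\mapsto\langle f,h\rangle$. The map $\theta_{Z_1}$ factors through restriction to the closure of $Z_1^*$, which has the same top degree cohomology as $Z_1^*$. If $x\notin Z_1$, then $E_x$ misses this closure, so $\langle\Pi_xf,h\rangle=0$ for all $f$. Hence $\E h$ is supported on $Z_1\cap F^d$.

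Let $w_1$ be the indicator of this set. Both $Z_1$ and its Frobenius conjugate contain the set, and both are cut out by polynomials of degree at most $\delta$. So $Z(w_1,\delta)$ lies in their intersection, which has dimension at most $n/2$. By \eqref{eq:planch} and part (b),
$$q\|h\|_2^2=\langle M_{w_1}h,h\rangle\le2(\delta+1)\|h\|_2^2\le\Big(\frac q2+2\Big)\|h\|_2^2.$$
Therefore $h=0$, and again $\theta_{Z_1}=0$.
\end{proof}

\section{Positivity}\label{sec:pos}
We finish by proving Lemma \ref{lem:pos}. Put $J=q^d+1$ and $O=\{1,\dots,J\}\times\{0,1\}$. For $o=(\omega,\epsilon)\in O$ write $\bar o=(\omega,1-\epsilon)$. A \emph{datum} consists of a very ample line bundle $L$ on $X$ with $\Phi(L)$ invertible, a nonzero class $f\in H^n_c(X)$, and effective divisors $Y_o$, $o\in O$. We require that $Y_{(1,1)}$ be linearly equivalent to a positive multiple of $A$, and that
\begin{equation}\label{eq:datum}
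Y_o+Y_{\bar o}\in|L|,\qquad(Af)|_{Y_o}=0,\qquad f|_{Y_o\cap Y_{\bar o}}=0\qquad(o\in O).
\end{equation}
The restrictions are taken in compactly supported cohomology. Given a list of data $(L_i,f_i,Y_{i,o})$, $1\le i\le N$, and a function $\varphi$ on $O^N$, put
$$\RR(\varphi)=\sum_{\oo\in O^N}\varphi(\oo)\bigotimes_{i=1}^N\Phi(Y_{i,o_i})f_i .$$
When two lists are concatenated, $\RR(\varphi\otimes\varphi')=\RR(\varphi)\otimes\RR(\varphi')$. A \emph{positive relation} is a function $\varphi:O^N\to\mathbb Q_{>0}$ with $\RR(\varphi)=0$. We show first that a failure of Lemma \ref{lem:pos} produces a positive relation, and then that positive relations do not exist.

\subsection{Constructing a relation}
Call a nonzero function $f$ on $P$ \emph{rigid} if the only functions $h$ for which $\E h\,\overline{\E f}$ is real valued are the real multiples of $f$.

\begin{lemma}\label{lem:rigid}
If $|P\setminus V|<q^n/(2n+1)$, then the rigid functions are open and dense among the functions supported on $V$.
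\end{lemma}
\begin{proof}
Rigidity says that a real linear system in $h$, whose coefficients depend linearly on $f$, has the largest possible rank. So one example supported on $V$ suffices.

Since $q>8n$, we can choose $\xi_1,\dots,\xi_{2n}\in F^n$, two on each coordinate axis, so that the numbers $Q(\xi_j)^2$ are distinct and nonzero. Put $\eta_j=(\xi_j,Q(\xi_j))$. Translating a function on $F^n$ shears its extension and multiplies it by a character, so translation preserves rigidity. Some translate of $\{0,\xi_1,\dots,\xi_{2n}\}$ lies in $V$. It is thus enough to show that $f=1_{\{0\}}+\varepsilon\sum_j1_{\{\eta_j\}}$ is rigid for small $\varepsilon>0$.

Extend $h$ by zero to $F^d$. The condition that $\E h\,\overline{\E f}$ be real reads
$$h(a)-\overline{h(-a)}+\varepsilon\sum_l\big(h(\eta_l+a)-\overline{h(\eta_l-a)}\big)=0\qquad(a\in F^d).$$
For $a\notin P\cup(-P)$ the first two terms vanish, and we divide the equation by $\varepsilon$. By semicontinuity of rank, it suffices to show that at $\varepsilon=0$ the solutions of the resulting system form a real line.

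At $\varepsilon=0$, the equations with $a\in P\cup(-P)$ force $h(0)$ to be real and $h$ to be supported on $P\cap(-P)=\{(\nu,0):Q(\nu)=0\}$. Let $\nu\ne0$ with $Q(\nu)=0$. Choose an axis on which $\nu$ has a nonzero coordinate. One of the two vectors $\xi_j$ on it satisfies $\nu\cdot\xi_j\notin\{0,Q(\xi_j)\}$. Then $a=(\nu,0)-\eta_j$ lies outside $P\cup(-P)$. Among the points $\eta_l\pm a$, only $\eta_j+a=(\nu,0)$ has last coordinate zero. The equation for $a$ therefore gives $h(\nu,0)=0$.
\end{proof}

The next argument follows the idea of P\'olya's theorem on forms that are positive on a simplex \cite{Po28}.

\begin{lemma}\label{lem:rel}
If Lemma \ref{lem:pos} fails, then some list of data has a positive relation.
\end{lemma}
\begin{proof}
Since $K$ is dense in $\mathbb C$, Lemma \ref{lem:rigid} gives a rigid $K$-valued function $f$ supported on $V$ with $\langle Mf,f\rangle<0$. For each $\tau\in\Gamma$ we build a datum with class $\tau f$ and line bundle $L=Y_\tau+2cA$, where $c$ is a large integer. Its first pair of divisors consists of $Y_\tau$ and a generic member of $|2cA|$. The other pairs consist of generic members of $|Y_\tau+cA-E_x|$ and $|cA+E_x|$, one pair for each $x\in F^d$. Here generic members are taken from finite dimensional systems embedding $X$, and in each pair the second divisor is chosen after the first.

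By (WL), each generic divisor $Y$ has $H^{n+2}_c(Y)=H^{n+4}_c(X)=0$. Together with the hypothesis on $Y_\tau$, this gives the second condition in \eqref{eq:datum}. It also shows that, for each pair $(Y,Y')$, the product of $Y'$ with $\tau f$ vanishes on $Y$. The Gysin map $H^n_c(Y\cap Y')\to H^{n+2}_c(Y)$ is bijective by (WL), so the third condition follows.

Let $M_o$ denote the matrices $\Phi(Y_o)$ for $\tau=1$. They are $M$, $2c$, $M+c-\Pi_x$ and $c+\Pi_x$. Since $\Gamma$ permutes the $\Pi_x$, we can number the pairs so that the matrices of the datum indexed by $\tau$ are $\tau M_o$. Let
$$\mathcal N=\Big\{\psi\in K^O:\ \sum_o\psi(o)M_of=0\Big\}.$$
No probability measure $\mu$ on $O$ annihilates $\mathcal N$. Otherwise, since $\mathcal N$ spans the corresponding complex kernel, there would be an $h$ with $\mu(o)=\langle M_of,h\rangle$ for all $o$. Then every $\langle\Pi_xf,h\rangle$ would be real, so $h$ would be a nonzero real multiple of $f$. But then $\mu(1,0)=\langle Mf,h\rangle$ and $\mu(1,1)=2c\langle f,h\rangle$ would have opposite signs.

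Now consider the list of all $|\Gamma|$ data. For $\psi$ in a basis of $\mathcal N$ and $\tau\in\Gamma$, the function $\oo\mapsto\tau(\psi(o_\tau))$ on $O^\Gamma$ lies in the kernel of $\RR$. Call these functions $\psi_1,\dots,\psi_m$. For any $\rho\in\Gamma$, the functions $\rho\psi_j$ include a basis of $\mathcal N$ evaluated at the coordinate $\rho^{-1}$. By the last paragraph and compactness, there is a $\delta>0$ such that
\begin{equation}\label{eq:polya}
\prod_{\rho\in\Gamma}\sum_{j=1}^m\Big|\int\rho\psi_j\,d\mu\Big|^2\ge\delta
\end{equation}
for every probability measure $\mu$ on $O^\Gamma$.

Repeat this list $b$ times. For $\oo_1,\dots,\oo_b\in O^\Gamma$, let $\varphi(\oo_1,\dots,\oo_b)$ be the average of
$$\prod_{\rho\in\Gamma}\sum_{j=1}^m\rho\psi_j(\oo_{\alpha_\rho})\,\overline{\rho\psi_j(\oo_{\beta_\rho})}$$
over all choices of $2|\Gamma|$ distinct indices $\alpha_\rho,\beta_\rho\in\{1,\dots,b\}$. After expansion, each term is a tensor product having some $\psi_j$ as a factor, so $\RR(\varphi)=0$. The group $\Gamma$ commutes with complex conjugation and permutes the terms of the average, so $\varphi$ is rational. Allowing repeated indices changes the average by a quantity that tends to zero uniformly as $b\to\infty$. It also turns the average into the left side of \eqref{eq:polya} for the empirical measure of $\oo_1,\dots,\oo_b$. Hence $\varphi>0$ for large $b$.
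\end{proof}

\subsection{Excluding a relation}
\begin{lemma}\label{lem:norel}
No list of data has a positive relation.
\end{lemma}
\begin{proof}
Suppose that $\varphi_1$ is one. We will construct a scheme on which an ample class kills $\bigotimes_i f_i$, contradicting (HL).

\smallskip\noindent\emph{Step 1: making the coefficients small.}
The function $\varphi_0=1-\varphi_1/\max\varphi_1$ satisfies $\RR(\varphi_0)=\RR(1)$ and $0\le\varphi_0\le\theta$ for some $\theta<1$. Fix an integer $a\ge1$ such that $aA$ and all the bundles $aA-Y_{i,o}$ are globally generated. Repeat the list $b$ times, let $N$ be the new length, and put $S=J^N$. Consider the vector
$$\mathbf v=2S\bigotimes_{j=1}^N\Phi(L_j)f_j+4aS\sum_{i=1}^N\bigotimes_{j=1}^N\Phi(L_j)^{1-\delta_{ij}}f_j .$$
Since $\sum_o\Phi(Y_{j,o})=J\Phi(L_j)$, the first term is $\RR(2)$. The term indexed by $i$ is $\RR(c_i1_{\{o_i=(1,1)\}})$, with $c_i$ rational and $0<c_i\le4aJ$. Each of these $N+1$ functions depends on only one of the $b$ blocks. Multiplying it by $\varphi_0$ in all the other blocks does not change its image under $\RR$. Now $4aJ(N+1)\theta^{b-1}\to0$ as $b\to\infty$. So for large $b$ there is a rational function $\varphi$ on $O^N$ with
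\begin{equation}\label{eq:small}
\RR(\varphi)=\mathbf v,\qquad0\le\varphi\le1.
\end{equation}

\smallskip\noindent\emph{Step 2: a family over the line.}
Let $T=\mathbb P^1$ and $\Theta=\mathcal O_T(1)$. Choose a set $\Sigma\subset T$ of $S$ points, labelled by the sequences $(\omega_1,\dots,\omega_N)\in\{1,\dots,J\}^N$. Let $g_{i,o}$ be an equation for $Y_{i,o}$. Let $\mathcal V_i$ be a finite dimensional space of sections of $L_i$ which embeds $X$ and contains the products $g_{i,o}g_{i,\bar o}$.

Consider the elements of $\mathcal V_i\otimes H^0(T,2S\Theta)$ whose value at each $(\omega_1,\dots,\omega_N)\in\Sigma$ is a scalar multiple of $g_{i,(\omega_i,0)}g_{i,(\omega_i,1)}$. This linear system contains all elements vanishing over $\Sigma$, so it embeds $X\times(T\setminus\Sigma)$. For $i=1,\dots,N$ in turn, choose a generic member $X_i\subset X\times T$. Its fibers are divisors on $X$, and those over $\Sigma$ have the form $Y_{i,o}+Y_{i,\bar o}$.

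Put $T_0=T\setminus\Sigma$. Once $X_i$ is chosen, let $T_i\subset T_{i-1}$ be a dense open set over which its fibers $Y$ are generic members of $\mathcal V_i$. By Bertini's theorem, (WL) and Poincar\'e duality, we may assume that these fibers are smooth, that $H^j_c(Y)=0$ for $j>n$, and that $H^n(X)\to H^n(Y)$ is injective. Put
$$\ZZ=X_1\times_T\dots\times_TX_N\subset X^N\times T.$$
This is a local complete intersection of pure dimension $nN+1$, flat over $T$. We need two facts about it.

\smallskip
(i) \emph{The class $Af_i$ vanishes on every fiber of $X_i\to T$.}

Choose $f'$ with $\Phi(L_i)f'=2Sf_i$, and consider $Af_i-\Theta f'\in\Ht^{n+2}(X_i)$. By \eqref{eq:datum} and (W), this class vanishes on the fibers over $\Sigma$, so it comes from $H^{n+2}_c(X_i|_{T_0})$. By (WL), the Gysin map identifies that group with $H^{n+4}_c(X\times T_0)=H^{n+4}_c(X\times T)$. The Gysin image of our class is
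$$(L_i+2S\Theta)(Af_i-\Theta f')=\Theta(2SAf_i-L_if')=0.$$
Hence $Af_i=\Theta f'$ on $X_i$. Since $\Theta$ is trivial on fibers, (i) follows.

\smallskip
(ii) \emph{A class in $\Ht^{nN+2}(\ZZ)$ is zero if it vanishes on every fiber and has zero Gysin image on $X^N\times T$.}

Let $\ZZ_i\subset X^N\times T$ be cut out by the equations of $X_1,\dots,X_i$, and put $m_i=ni+(n+2)(N-i)+2$. Project $\ZZ_{i-1}|_{T_{i-1}}$ to $X\times T_{i-1}$ using the $i$-th factor. By the K\"unneth formula, the direct image with compact supports lies in degrees at most $n(i-1)+(n+2)(N-i)=m_i-(n+2)$. This complex is fixed before $X_i$ is chosen. So (W) and (WL) give
$$\Ht^{m_i}(\ZZ_i|_{T_i})\hookrightarrow\Ht^{m_i}(\ZZ_i|_{T_{i-1}})\xrightarrow{\ \sim\ }\Ht^{m_{i-1}}(\ZZ_{i-1}|_{T_{i-1}}).$$
Composing these maps and using (W) once more, we see that the Gysin map to $X^N\times T$ is injective on $\Ht^{nN+2}(\ZZ|_{T_N})$. A class vanishing on all fibers comes from this group, which proves (ii).

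\smallskip\noindent\emph{Step 3: an ample class.}
Obtain an open set $\Omega\subset X^N\times T$ as follows. Over each $(\omega_1,\dots,\omega_N)\in\Sigma$, delete the points whose $i$-th coordinate lies in $Y_{i,(\omega_i,0)}\cap Y_{i,(\omega_i,1)}$ for some $i$. Put $\ZZ^\circ=\ZZ\cap\Omega$. Each $\oo\in O^N$ determines a point $s\in\Sigma$ and a subscheme
$$\ZZ_\oo=\big(Y_{1,o_1}\times\dots\times Y_{N,o_N}\times\{s\}\big)\cap\Omega.$$
The fiber of $\ZZ^\circ$ over $s$ is the disjoint union of the $2^N$ schemes $\ZZ_\oo$ lying over it. Each is therefore a Cartier divisor on $\ZZ^\circ$, defined near its support by a linear form $\lambda_s$ on $T$ vanishing at $s$. Let $A_i$ be the pullback of $A$ from the $i$-th factor, and put
$$\Lambda_0=a\sum_iA_i+S\Theta,\qquad\Lambda=2\Lambda_0-\sum_\oo\varphi(\oo)\ZZ_\oo .$$
We claim that the $\mathbb Q$-divisor $\Lambda$ is ample on $\ZZ^\circ$. Since $\Lambda_0$ is ample, it suffices to show that $m(\Lambda-\Lambda_0)$ is globally generated, where $m$ is a common denominator for the values of $\varphi$. Its sections are the sections of $m\Lambda_0$ that are divisible by $\lambda_s^{m\varphi(\oo)}$ near each $\ZZ_\oo$.

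Away from the fibers over $\Sigma$, the multiples of $\prod_{s\in\Sigma}\lambda_s^m$ generate it. For a given $\oo$ over $s$, take
$$\lambda_s^{m\varphi(\oo)}\prod_{s'\in\Sigma\setminus\{s\}}\lambda_{s'}^m\ \prod_{i=1}^Ng_{i,\bar o_i}^m$$
and multiply it by sections of the globally generated bundle $m\sum_i(aA_i-Y_{i,\bar o_i})+m(1-\varphi(\oo))\Theta$. If $\oo'\ne\oo$ also lies over $s$, then $o_i'=\bar o_i$ for some $i$. Near $\ZZ_{\oo'}$ the section $g_{i,o_i}$ is a unit and $g_{i,o_i}g_{i,\bar o_i}$ is divisible by $\lambda_s$. So our products are divisible by $\lambda_s^m$ there. Since $\varphi\le1$, they are sections of $m(\Lambda-\Lambda_0)$. Near $\ZZ_\oo$ every $g_{i,\bar o_i}$ is a unit, so they generate this bundle along $\ZZ_\oo$. This proves the claim.

\smallskip\noindent\emph{Step 4: the contradiction.}
Let $\mathbf f=f_1\otimes\dots\otimes f_N\in\Ht^{nN}(X^N\times T)$. By the last condition in \eqref{eq:datum} and (W), it lifts to $\Ht^{nN}(\Omega)$. Let $\mathbf f^\circ$ be the restriction of this lift to $\ZZ^\circ$. By (W) we may regard $\Lambda\mathbf f^\circ$ as an element of $\Ht^{nN+2}(\ZZ)$.

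This element vanishes on every fiber. For the terms involving $A_i$ this follows from (i). For the other terms it holds because $\Theta$ and $\mathcal O(\ZZ_\oo)$ are trivial on every fiber of $\ZZ^\circ$.

The cycle class of $\ZZ$ is $\prod_j(L_j+2S\Theta)$, and the cycle class of $\ZZ_\oo$ in $\Omega$ is the restriction of $\Theta\prod_iY_{i,o_i}$. By the projection formula, the Gysin image of $\Lambda\mathbf f^\circ$ on $X^N\times T$ is
$$\Big(2a\sum_iA_i+2S\Theta\Big)\prod_j(L_j+2S\Theta)\,\mathbf f-\sum_\oo\varphi(\oo)\,\Theta\prod_iY_{i,o_i}\,\mathbf f .$$
Since $\Theta^2=0$ and $A_iL_if_i\in H^{n+4}_c(X)=0$, this equals $\Theta A_1\cdots A_N(\mathbf v-\RR(\varphi))$, which is zero by \eqref{eq:small}. Now (ii) gives $\Lambda\mathbf f^\circ=0$.

By (HL), the class $\mathbf f^\circ$ vanishes in the ordinary cohomology of the smooth locus of $\ZZ^\circ$. This locus contains the fiber over any point of $T_N$, so $\mathbf f^\circ$ vanishes in the ordinary cohomology of that fiber. But there it is the tensor product of the restrictions of the $f_i$. Each restriction is nonzero, by Lemma \ref{lem:model} and the choice of $T_i$. This is a contradiction.
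\end{proof}

Lemmas \ref{lem:rel} and \ref{lem:norel} prove Lemma \ref{lem:pos}, and with it Lemma \ref{lem:key} and Theorem \ref{thm:main}.

\end{document}
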